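\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Fo}{{\mathcal F}}
\newcommand{\Ka}{{\mathcal K}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\flip}{\operatorname{flip}}
\newcommand{\nm}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\sloppy
\title[Two $q$--deformed Gaussian variables]{Two $q$--deformed Gaussian Variables Need Not Generate a Free Group Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_q(n)$ be the von Neumann algebra generated by $n$ $q$--deformed Gaussian variables. We prove that there is a constant $q_0<1$ such that, for $q_0<q<1$ and every $n\geq2$, the factor $\Gamma_q(n)$ is not isomorphic to any interpolated free group factor. For finite $n$ it is not even elementarily equivalent to a free group factor. For every fixed finite $n\geq2$, in particular for $n=2$, the factors $\Gamma_q(n)$ fall into infinitely many stable isomorphism classes.
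\end{abstract}

\maketitle

\section{Introduction}
\subsection{The $q$--Gaussian factors}
Let $-1<q<1$ and $2\leq n\leq\infty$. Bo\.zejko and Speicher \cite{BS} constructed operators $a_1,\dots,a_n$ and a vacuum vector $\Omega$ such that
$$a_\mu a_\nu^*-q\,a_\nu^*a_\mu=\delta_{\mu\nu},\qquad a_\mu\Omega=0.$$
The $q$--deformed Gaussian variables $G_\mu=a_\mu+a_\mu^*$ generate a von Neumann algebra $\Gamma_q(n)$ with the faithful trace $\tau(x)=\langle x\Omega,\Omega\rangle$, see \cite{BKS}. For $q=0$ this is the free group factor $L(\FF_n)$.

\'Sniady \cite{Sn1} obtained the variables $G_\mu$, for $0<q<1$, as limits of Gaussian random matrices. Among the open questions on $\Gamma_q(n)$ he singled out the following one: are these algebras different from the free group factors? More generally, one asks whether $\Gamma_q(n)$ depends on $q$ when $n$ is fixed.

\subsubsection{Earlier results}
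The algebra $\Gamma_q(n)$ is always a $II_1$ factor \cite{Ri} and it is not injective \cite{No}. For finite $n$ it resembles a free group factor in many ways: it is strongly solid \cite{Av} and its generators have a conjugate system \cite{MS}. Guionnet and Shlyakhtenko \cite{GS} proved that $\Gamma_q(n)\cong L(\FF_n)$ if $n$ is finite and $|q|$ is smaller than a constant depending on $n$. An isomorphism between all the free group factors was announced recently \cite{OAI}; we shall not use it.

For infinitely many generators Caspers \cite{Ca}, following \cite{BCKW}, showed that $\Gamma_q(\infty)\not\cong L(\FF_\infty)$ if $q\neq0$. Ding and Yang \cite{DY} showed that $\Gamma_q(\infty)$ determines $q$. These proofs rest on a failure of the Akemann--Ostrand property which is specific to $n=\infty$. For finite $n$ the problem is listed as open in \cite{DY,AJW}.

\subsubsection{The results}
We show that \emph{$\Gamma_q(n)$ depends on $q$ for every $n\geq2$.} There is a single constant $q_0<1$ such that none of the factors $\Gamma_q(n)$ with $q>q_0$ is an interpolated free group factor. Thus $\Gamma_q(2)$ is isomorphic to $L(\FF_2)$ for $q$ near $0$, but not for $q$ near $1$.

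Moreover, a given factor $\Gamma_{q'}(n')$ with finite $n'$ is not stably isomorphic to $\Gamma_q(n)$ once $q$ is close enough to $1$. Hence the isomorphism class of $\Gamma_q(2)$ changes infinitely many times as $q\to1$. Finally, for finite $n$ and $q$ near $1$ the difference between $\Gamma_q(n)$ and the free group factors is visible in their ultrapowers.

We do not treat $q$ near $-1$, and we do not locate the value of $q$ at which the isomorphism class first changes.

\subsection{Overview of the paper}
Sect.~\ref{sec:heur} is an informal account of the argument.

In Sect.~\ref{sec:model} we construct in $\Gamma_q(2)$ a large family of Wick words which almost commute and which are nevertheless uniformly non--amenable.

In Sect.~\ref{sec:main} we state the main theorem and deduce it from the properties of this family. The tools are Popa's malleable deformation and his spectral gap argument \cite{Po2}, adapted to $q$--Gaussian algebras by Avsec \cite{Av}. What is new is a way of running this argument when the commutation is only approximate.

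Sect.~\ref{sec:ultra} deals with ultrapowers, and Sect.~\ref{sec:tech} contains the proofs of the technical lemmas.

\section{Heuristics of Almost Commuting Words}
\label{sec:heur}
Nothing in this section is used in the proofs. Put $\lambda=1-q$.

In \'Sniady's matrices a definite amount of non--commutativity is built from a great number of summands with very small overlaps. We look for something similar inside $\Gamma_q(2)$. Interchanging two Wick words of length $k$ costs $k^2$ crossings, so they should almost commute if $\lambda k^2$ is small. On the other hand there are $2^k$ such words, which is more than any power of $1/\lambda$ if $k\gg\log(1/\lambda)$. The words of such an intermediate length should therefore be almost commutative in pairs, but far from amenable as a family.

The known Khintchine inequalities \cite{No} cannot see this, because their constants are exponential in $1/\lambda$. We shall bound these constants for \emph{typical} vectors. At $q=1$ the tensor algebra is the enveloping algebra of a free Lie algebra, and a typical element of degree $k$ is a product of about $\log k$ Lie elements. Each of them should cost a factor $1/\lambda$. The resulting constant $\lambda^{-\log k}$ is harmless, and we obtain it from an exact determinant formula.

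Now suppose that such a family lies in a free group factor, and let $\alpha_t$ be the free deformation. Popa's argument turns an approximate intertwiner between the family and its image under $\alpha_t$ into one for $\alpha_{2t}$. Repeating this we would reach $t=\pi/2$, where no intertwiner exists. However, each step loses a part of the support of the intertwiner, and there is no bound on the number of steps. We repair the loss at every step by averaging over the unitaries $e^{\ii\sigma G_\mu}$, with $\sigma$ slightly smaller than $\lambda^{-1/2}$. They have a spectral gap, so the averaging enlarges the support, and the gain is larger than all the errors.

\section{A Family of Almost Commuting Wick Words}
\label{sec:model}
\subsection{Notations}
We refer to \cite{BS,BKS} for the following facts. Let $0<q<1$ and $M=\Gamma_q(n)$. The space $L^2(M)$ is the $q$--Fock space $\Fo$, spanned by the words in the letters $e_1,\dots,e_n$. In degree $j$ the scalar product, linear in the first variable, is
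$$\langle\xi,\eta\rangle=\langle\Pi_j\xi,\eta\rangle_0,\qquad \Pi_j=\sum_{\pi\in S_j}q^{{\rm inv}(\pi)}\pi,$$
where the words are orthonormal for $\langle\cdot,\cdot\rangle_0$. Let $\ell(\xi)$ and $r(\xi)$ be the operators of concatenation with $\xi$ on the left and on the right. We write $\ell_\mu=\ell(e_\mu)=a_\mu^*$ and $r_\mu=r(e_\mu)$, and $N$ denotes the degree. Then
\begin{equation}\label{eq:rel}
\ell_\mu^*\ell_\nu=\delta_{\mu\nu}+q\ell_\nu\ell_\mu^*,\qquad
\ell_\mu^*r_\nu=r_\nu\ell_\mu^*+\delta_{\mu\nu}q^N,\qquad
\sum_\mu\ell_\mu\ell_\mu^*\leq\frac{1-q^N}{1-q},
\end{equation}
and the same holds with $\ell$ and $r$ interchanged.

The Wick word $W(\xi)\in M$ is defined by $W(\xi)\Omega=\xi$. The antilinear reversal of words $J$ satisfies $W(\xi)^*=W(J\xi)$, and $Jx^*J$ is the right multiplication by $x$. In particular
$$\ad G_\mu=[G_\mu,\,\cdot\,]=d_\mu+d_\mu^*,\qquad\text{where } d_\mu=\ell_\mu-r_\mu .$$

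A bimodule over $M$ is \emph{weakly coarse} if the action of $M\otimes M^{\rm op}$ on it is continuous for the minimal tensor norm. For a random element $x$ we put $\nm{x}_p=(\E\|x\|_p^p)^{1/p}$, and we use $\nm{\cdot}_2$ also for random vectors in Hilbert spaces.

\subsection{Shuffle operators}
Let $F_j\subset\Fo$ be the span of the words of length $j$ in the two letters $e_1,e_2$. For a sequence $\ba=(j_1,\dots,j_r)$ of nonnegative integers with sum $j$ let
$$m_\ba:F_{j_1}\otimes\cdots\otimes F_{j_r}\to F_j,\qquad \Delta_\ba=m_\ba^*,\qquad R_\ba=m_\ba\Delta_\ba\geq0,$$
where $m_\ba$ is the concatenation. Explicitly, $\Delta_\ba$ sends a word to a sum over all colourings $f$ of its positions which use the colour $s$ exactly $j_s$ times. The colouring $f$ contributes the tensor product of the $r$ monochromatic subwords, with the weight $q^{\#\{x<y:\,f(x)>f(y)\}}$. Thus, in the basis of words, the entries of $R_\ba$ are polynomials in $q$ of degree at most $j^2$ with nonnegative coefficients.

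If we write $\Delta_{a,b}\xi=\sum\xi_{(1)}\otimes\xi_{(2)}$, the Wick formula of \cite{BKS} reads
\begin{equation}\label{eq:wick}
W(\xi)=\sum_{a+b=j}\ \sum\ell(\xi_{(1)})\,\ell(J\xi_{(2)})^*,\qquad\xi\in F_j.
\end{equation}
The \emph{relative} dimension or codimension of a subspace of $F_j$ is the usual one divided by $2^j$, and $\tr=2^{-j}\Tr$.

\subsection{Parameters}
We put
$$\lambda=1-q,\qquad k=\big\lfloor(\log1/\lambda)^4\big\rfloor,\qquad\eps=e^{-(\log k)^2},\qquad c_0=\lfloor(\log k)^3\rfloor .$$
From now on $q$ is sufficiently close to $1$. All asymptotic statements refer to $q\to1$ and are uniform in $n$.

A quantity is \emph{moderate} if it is at most $\eps^{-o(1)}$, and \emph{negligible} if it is $O(\eps^A)$ for every $A$. Powers of $k$ are moderate. Positive powers of $\lambda$ and of $2^{-c_0}$ are negligible. By H\"older's inequality, if an element has a negligible $L^2$ norm and a moderate $L^p$ norm for each fixed $p<\infty$, then each of these norms is negligible.

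\subsection{The elements $W_i$}
The next three lemmas will be proved in Sect.~\ref{sec:tech}.

\begin{lemma}\label{lem:norm}
There is a $J$--invariant subspace $V_1\subset F_k$ of relative codimension $O(k^{-1/4}\log k)$ with the following property. If $\xi_1,\dots,\xi_D\in V_1$ are orthonormal and $\pi,\pi'$ are commuting representations of $C^*(\ell_1,\ell_2)$ and $C^*(r_1,r_2)$, then
$$\Big\|\sum_{i}\pi\big(W(\xi_i)\big)\,\pi'\big(JW(\xi_i)J\big)\Big\|\leq e^{k/5}\sqrt D.$$
\end{lemma}

\begin{lemma}\label{lem:mom}
There are $J$--invariant subspaces $E_j\subset F_j$, $j\leq2k$, of relative codimension at most $k^{-10}$ such that the following holds, uniformly in unit vectors $\xi\in E_j$ and $\eta\in E_{j'}$. The norms $\|\Delta_{a,b,c}\xi\|$ are moderate. For each fixed $p<\infty$ the norm $\|W(\xi)\|_p$ is moderate and $\|[W(\xi),W(\eta)]\|_p$ is negligible.
\end{lemma}

\begin{lemma}\label{lem:sieve}
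Let $Z=\sum_{c=1}^{c_0}(R_{c,k-c}+R_{k-c,c})$. The spectral subspace $V_2\subset F_k$ on which $Z\leq e^{-(\log k)^4}$ has relative dimension at least $(\log k)^{-7}$.
\end{lemma}

Put $r_0=\lfloor\log_2k\rfloor$. Let $V_3$ consist of those $\xi\in F_k$ which are mapped into the appropriate $E_j$ by every product of at most $r_0$ of the operators $d_1,d_2,d_1^*,d_2^*$, including the empty product. Its relative codimension is at most $\sum_{r\leq r_0}8^rk^{-10}\leq2k^{-7}$. Since $JZJ=Z$ and $Jd_\mu J=-d_\mu$, the space
$$V=V_1\cap V_2\cap V_3$$
is $J$--invariant. Its dimension $D$ is at least $2^k/k$. We choose an orthonormal basis $\xi_1,\dots,\xi_D$ of $V$ with $J\xi_i=\xi_i$ and define selfadjoint elements
$$W_i=W(\xi_i),\qquad h=\frac1D\sum_iW_i^2 .$$
Inside $\E$ and $\nm{\cdot}$ the indexes $i,i_1,i_2,\dots$ are uniformly distributed on $\{1,\dots,D\}$ and independent of each other and of everything else. We write
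$$\nabla^rx=[W_{i_r},[\dots,[W_{i_1},x]\dots]].$$

\subsection{The random unitary $U$}
Let $X=e^{\ii\sigma G_\mu}$, where $\mu\in\{1,2\}$ and $\sigma\in[-\eps/\sqrt\lambda,\eps/\sqrt\lambda]$ are uniformly distributed. Put $s=(2\max_i\|W_i\|)^{-1}$. Let $Y$ be a product of $L=\lceil\eps^{-50}s^{-2}\rceil$ factors $e^{\pm\ii sW_i}$ with uniformly distributed signs and indexes. All these choices are independent. We define
$$U=YX,\qquad {\mathcal R}(\zeta)=\E\,U\zeta U^*,$$
where $\zeta$ is a vector in any $M$--bimodule.

\section{The Main Theorem}
\label{sec:main}
An amplification of a $II_1$ factor $P$ is an algebra $e(P\otimes M_d(\C))e$, where $e$ is a nonzero projection.

\begin{theorem}\label{th:main}
Let $-1<q'<1$ and $2\leq n'\leq\infty$, and assume that $n'<\infty$ or $q'=0$. There is $q_0=q_0(q',n')<1$ such that, for all $q_0<q<1$ and all $2\leq n\leq\infty$, the factor $\Gamma_q(n)$ is not isomorphic to any amplification of $\Gamma_{q'}(n')$.
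\end{theorem}

The interpolated free group factors are $L(\FF_\infty)=\Gamma_0(\infty)$ and the amplifications of $L(\FF_2)=\Gamma_0(2)$, see \cite{Dy,Ra}. This gives the first part of the next corollary. The second part follows by applying the theorem repeatedly.

\begin{corollary}
There is $q_0<1$ such that $\Gamma_q(n)$ is not an interpolated free group factor for any $q_0<q<1$ and $n\geq2$. For every finite $n\geq2$ there is a sequence $q_j\to1$ such that the factors $\Gamma_{q_j}(n)$ are pairwise not stably isomorphic.
\end{corollary}

\begin{remark}
For finite $n\geq2$ the $C^*$--algebra generated by $G_1,\dots,G_n$ has a unique trace \cite{AJW}. Hence these $C^*$--algebras also fall into infinitely many isomorphism classes for each such $n$.
\end{remark}

We need two auxiliary statements, whose proofs are postponed to Sect.~\ref{sec:tech}. The first contains everything we shall use about $\Gamma_q(n)$.

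\begin{proposition}\label{prop:family}
The objects constructed in Sect.~\ref{sec:model} have the following properties.
\begin{enumerate}
\item\label{p:mom} $\max_i\|W_i\|_p$ is moderate for each fixed $p<\infty$.
\item\label{p:h} $\|h-1\|_2$ is negligible.
\item\label{p:min} (non--amenability) $\|\E\,W_i\otimes W_i^{\rm op}\|_{\min}\leq e^{-k/10}$.
\item\label{p:gap} (mixing) $\|{\mathcal R}(x)\|_2^2\leq(1-\eps^3)\|x\|_2^2$ for all $x\in M$ with $\tau(x)=0$.
\item\label{p:smooth} (smoothing) $\nm{[W_i,{\mathcal R}(\zeta)]}_2\leq2\eps^{25}\|\zeta\|$ for every vector $\zeta$ in an $M$--bimodule.
\item\label{p:comm} (almost commutation) $\nm{\nabla^{10}(U_1^*U_2)}_2\leq\eps^{10-o(1)}$, where $U_1,U_2$ are independent copies of $U$.
\end{enumerate}
\end{proposition}

The second concerns $P=\Gamma_{q'}(n')$. Let $H=\R^{n'}$, and let $\tilde P\supset P$ be the $q'$--Gaussian algebra of $H\oplus H$, with $P$ corresponding to $H\oplus0$. By second quantisation, the rotations of $H\oplus H$ and the reflection $1\oplus(-1)$ give trace preserving automorphisms $\alpha_t$ and $\beta$ of $\tilde P$. The group $(\alpha_t)$ is pointwise continuous in $L^2$, and
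$$\beta|_P={\rm id},\qquad\beta\alpha_t=\alpha_{-t}\beta.$$
We extend these automorphisms to $Q=\tilde P\otimes M_d(\C)$. Given a nonzero projection $e\in P\otimes M_d(\C)$, we put $P^e=e(P\otimes M_d(\C))e$ and normalise the trace of $Q$ by $\tau(e)=1$. Consider the $P^e$--bimodules
$$\Ka=eL^2(Q)e\ominus L^2(P^e),\qquad\Ka'=eL^2(Q)\alpha_{\pi/2}(e),$$
where the right action on $\Ka'$ is through $\alpha_{\pi/2}$.

\begin{lemma}\label{lem:bimod}
There is a constant $K=K(q',n')$ such that for every $z\in\Ka$ and for every $z\in\Ka'$ there is a vector $\zeta$ in a weakly coarse $P^e$--bimodule with
$$\langle x\zeta,\zeta\rangle=\langle xz,z\rangle,\qquad\|[x,\zeta]\|\leq K\|[x,z]\|_2\qquad\text{for all }x=x^*\in P^e.$$
\end{lemma}

We shall also use two well known inequalities. If $x,y$ are selfadjoint and $f$ is a Lipschitz function, then
\begin{equation}\label{eq:lip}
\|[x,f(y)]\|_2\leq{\rm Lip}(f)\,\|[x,y]\|_2 .
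\end{equation}
If $x,y\geq0$, then $\|x-y\|_2^2\leq\|x^2-y^2\|_1$ (the Powers--St\o rmer inequality).

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $M=\Gamma_q(n)$ can be identified with some $P^e$ along a sequence $q\to1$. The numbers $n,d$ and the projection $e$ may depend on $q$. In a weakly coarse bimodule property (\ref{p:min}) gives
$$\nm{[W_i,\zeta]}_2^2=\langle h\zeta,\zeta\rangle+\langle\zeta h,\zeta\rangle-2\E\langle W_i\zeta W_i,\zeta\rangle\geq\langle h\zeta,\zeta\rangle-2e^{-k/10}\|\zeta\|^2 .$$
By Lemma \ref{lem:bimod} it follows that, for bounded $z$ in $\Ka$ or in $\Ka'$,
\begin{equation}\label{eq:gap}
\|z\|_2^2\leq2K^2\nm{[W_i,z]}_2^2+2\|h-1\|_2\,\|z\|_4^2 .
\end{equation}

Call $t>0$ \emph{good} if there is a contraction $v\in eQ\alpha_t(e)$ such that
$$\tau(v^*v)\geq\tfrac12,\qquad\nm{\partial_iv}_2\leq\eps^{20},\qquad\text{where }\partial_iv=W_iv-v\alpha_t(W_i).$$
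For a fixed $q$ all sufficiently small $t$ are good, with $v=e\alpha_t(e)$. By (\ref{eq:gap}) for $\Ka'$ and property (\ref{p:h}), the number $\pi/2$ is not good. We shall obtain a contradiction by proving that if $t$ is good then so is $2t$. All the estimates below are uniform in $t$.

\emph{Step 1: $v$ almost conjugates $\alpha_t(U_1^*U_2)$ into $M$.} Put
$$y=U_1^*U_2,\qquad z=v\alpha_t(y)v^*,\qquad\gamma_r=\nm{(1-E_M)\nabla^rz}_2,$$
where $E_M:eQe\to M$ is the conditional expectation. It commutes with $\ad W_i$. We apply (\ref{eq:gap}) to $(1-E_M)\nabla^rz$ and take the expectation. By properties (\ref{p:mom}) and (\ref{p:h}) we get $\gamma_r\leq2K\gamma_{r+1}$ for $r<10$, up to a negligible error.

For $b\in M$ we have
$$[W_i,v\alpha_t(b)v^*]=v\alpha_t([W_i,b])v^*+(\partial_iv)\alpha_t(b)v^*-v\alpha_t(b)(\partial_iv)^*.$$
Hence $\nabla^{10}z-v\alpha_t(\nabla^{10}y)v^*$ is a sum of boundedly many products. Each of them consists of one factor $\partial_iv$ or its adjoint, nine factors $W_j$ or $\alpha_t(W_j)$, and some contractions. Since
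$$\nm{\partial_iv}_3\leq\nm{\partial_iv}_2^{1/2}\,\nm{\partial_iv}_6^{1/2}\leq\eps^{10-o(1)},$$
H\"older's inequality and property (\ref{p:comm}) give $\gamma_{10}\leq\eps^{10-o(1)}$. Therefore $\gamma_0\leq\eps^9$. As $\beta$ fixes $M$,
\begin{equation}\label{eq:beta}
\nm{\beta(z)-z}_2\leq2\eps^9 .
\end{equation}

\emph{Step 2: doubling.} Let $g=v^*v$. We define contractions
$$\bar g=\E\,\alpha_t(U)\,g\,\alpha_t(U)^*,\qquad w=\E\,\alpha_{-t}(U)\,\beta(v)^*v\,\alpha_t(U)^*\in\alpha_{-t}(e)Q\alpha_t(e).$$
By property (\ref{p:smooth}),
\begin{equation}\label{eq:w}
\nm{\alpha_{-t}(W_i)w-w\alpha_t(W_i)}_2\leq2\eps^{25}.
\end{equation}
Since $\beta(z)=\beta(v)\alpha_{-t}(y)\beta(v)^*$, we have
$$w^*w=\E\,\alpha_t(U_1)v^*\beta(z)v\alpha_t(U_2)^*,\qquad\bar g^2=\E\,\alpha_t(U_1)v^*zv\alpha_t(U_2)^* .$$
From (\ref{eq:beta}) and the Powers--St\o rmer inequality we get
\begin{equation}\label{eq:ps}
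\big\||w|-\bar g\big\|_2\leq\eps^4.
\end{equation}

\emph{Step 3: recovering the support.} We have $[\alpha_t(W_i),g]=v^*\partial_iv-(\partial_iv)^*v$. We apply (\ref{eq:gap}) to $(1-E_M)\alpha_{-t}(g)$. It shows that $g$ is within $O(\eps^{20})$, in $L^2$, of its conditional expectation onto $\alpha_t(M)$. Put $\rho=\tau(g)=\tau(\bar g)\in[\frac12,1]$. Since $0\leq g\leq1$, property (\ref{p:gap}) gives
$$\tau(\bar g^2)\leq\rho^2+(1-\eps^3)(\rho-\rho^2)+O(\eps^{20}).$$
Together with (\ref{eq:ps}) this yields
\begin{equation}\label{eq:gain}
\tau\big(2|w|-|w|^2\big)\geq\rho+\eps^3\rho(1-\rho)-O(\eps^4)\geq\tfrac12+\tfrac14\eps^3-O(\eps^4).
\end{equation}

Let $f(x)=\min(\eps^{-2}x,\sqrt{2x-x^2})$ on $[0,1]$, extended to an odd function. It is concave on $[0,1]$, so ${\rm Lip}(f)=\eps^{-2}$. Moreover $2x-x^2-4\eps^4\leq f(x)^2\leq1$ on $[0,1]$. Let $w=u|w|$ be the polar decomposition and put $w'=uf(|w|)$. This is a contraction, and $\tau(w'^*w')\geq\frac12$ by (\ref{eq:gain}).

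We apply (\ref{eq:lip}) to the matrices $\alpha_{-t}(W_i)\oplus\alpha_t(W_i)$ and $\left[\begin{smallmatrix}0&w\\w^*&0\end{smallmatrix}\right]$. By (\ref{eq:w}),
$$\nm{\alpha_{-t}(W_i)w'-w'\alpha_t(W_i)}_2\leq2\eps^{23}\leq\eps^{20}.$$
Thus $\alpha_t(w')\in eQ\alpha_{2t}(e)$ shows that $2t$ is good.
\end{proof}

\section{Ultrapowers}
\label{sec:ultra}
Two $II_1$ factors are elementarily equivalent if they have isomorphic ultrapowers. Peterson \cite{Pe} recently separated the free group factors in this sense from property (T) factors and from matrix ultraproducts. The same can be done for the $q$--Gaussian factors.

\begin{theorem}
There is $q_0<1$ such that, for $q_0<q<1$, $2\leq n<\infty$ and $2\leq n'\leq\infty$, the factors $\Gamma_q(n)$ and $L(\FF_{n'})$ are not elementarily equivalent.
\end{theorem}

\begin{proof}
For finite $n$ the operator $q^N$ is compact. By (\ref{eq:rel}) the algebras $C^*(\ell_1,\ell_2)$ and $C^*(r_1,r_2)$ commute in the Calkin algebra. By Lemma \ref{lem:norm}, the operator $x\mapsto\E W_ixW_i$ on $L^2(M)$ has essential norm at most $e^{-k/10}$. Hence there are finitely many Wick words $y_l$ such that
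\begin{equation}\label{eq:ess}
\|\E\,W_ixW_i\|_2\leq2e^{-k/10}\|x\|_2+\sum_l|\tau(y_lx)|,\qquad x\in M.
\end{equation}
This inequality and property (\ref{p:gap}) hold also in every ultrapower of $M$.

Suppose that an ultrapower of $M$ is an ultrapower of $P=L(\FF_{n'})$, and let $\delta>0$. We lift the finitely many elements $G_1,G_2,W_i,y_l$ to $P$, preserving selfadjointness and the bounds on the norms. We define $U$ from the lifts by the same formula, with the same $s$ and $L$. Property (\ref{p:smooth}) persists, because its proof uses only the bounds on the norms.

For almost all coordinates, the finitely many $L^p$ estimates from (\ref{p:mom}), (\ref{p:h}), (\ref{p:comm}) used in Sect.~\ref{sec:main} hold up to an error $\delta$. So do (\ref{eq:ess}) and property (\ref{p:gap}), simultaneously for all contractions $x\in P$. Indeed, otherwise the counterexamples would give a counterexample in the ultrapower. We fix such a coordinate.

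By a theorem of Popa \cite{Po1}, an ultrapower of $P$ contains a Haar unitary $u$ which is free from $P$. We identify $\tilde P=P*P$ with the algebra generated by $P$ and $uPu^*$, so that $\alpha_{\pi/2}(x)=uxu^*$ for $x\in P$. We take $e=1$.

Apply (\ref{eq:ess}) in this ultrapower to $x=z$ for $z\in\Ka$, and to $x=zu$ for $z\in\Ka'$. In both cases $x$ is orthogonal to $P$, so the last sum vanishes. Expanding $\nm{[W_i,z]}_2^2$ as before, we obtain (\ref{eq:gap}) with $K=1$ and an additional error $4\delta\|z\|^2$.

The proof of Theorem \ref{th:main} uses property (\ref{p:min}) only through (\ref{eq:gap}), and only for elements whose norms are bounded in terms of $q$. It uses property (\ref{p:gap}) only for contractions. We may choose $\delta$ after $q$, so that all the additional errors are negligible. The same proof then gives a contradiction for $q$ close to $1$.
\end{proof}

\section{Proofs of Technical Lemmas}
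\label{sec:tech}
In this section $C$ denotes a positive absolute constant, which may change from line to line.

\subsection{Norms of typical Wick words}
The reduction to creation operators in the next proof follows \cite{No}. The determinant in Step 2 is a relative of Zagier's determinant \cite{Za}.

\begin{proof}[Proof of Lemma \ref{lem:norm}]
\emph{Step 1: a weight which dominates the creation operators.} We define operators $\omega_a$ on $F_a$ by $\omega_0=1$ and
\begin{equation}\label{eq:omega}
\omega_a=\sum_{c=0}^aq^{c^2}\,m_{a-c,c}(1\otimes\omega_c)\Delta_{a-c,c}.
\end{equation}
The last summand is $q^{a^2}\omega_a$, so this determines $\omega_a$, and $\omega_a\geq1$. Let $C_a:F_a\otimes\Fo\to\Fo$ be the concatenation. We claim that
\begin{equation}\label{eq:row}
C_a^*C_a\leq\omega_a\otimes1 .
\end{equation}

For $\xi,\eta\in F_a$, normal ordering by means of (\ref{eq:rel}) gives
\begin{equation}\label{eq:normal}
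\ell(\eta)^*\ell(\xi)=\sum_{c=0}^aq^{c^2}\sum\langle\xi_{(1)},\eta_{(1)}\rangle\,\ell(\xi_{(2)})\ell(\eta_{(2)})^*,
\end{equation}
where both vectors are split by $\Delta_{a-c,c}$. The factor $q^{c^2}$ counts the crossings between the uncontracted creation and annihilation operators. In other words,
$$C_a^*C_a=\sum_cq^{c^2}(m_{a-c,c}\otimes1)(1\otimes T_c)(\Delta_{a-c,c}\otimes1),$$
where $T_c=(1\otimes C_c)(\flip\otimes1)(1\otimes C_c^*)$ acts on $F_c\otimes\Fo$.

Write $C_c=K_c(\omega_c^{1/2}\otimes1)$. On $F_c\otimes F_c$ we have
$$(1\otimes\omega_c^{1/2})\flip(1\otimes\omega_c^{1/2})=(\omega_c^{1/2}\otimes1)\flip(\omega_c^{1/2}\otimes1),$$
and so $T_c\leq\|K_c\|^2\,\omega_c\otimes1$. If $\|K_c\|\leq1$ for $c<a$, then (\ref{eq:omega}) gives $\|K_a\|^2\leq1-q^{a^2}+q^{a^2}\|K_a\|^2$. Thus $\|K_a\|\leq1$, and (\ref{eq:row}) follows by induction.

\emph{Step 2: the determinant.} For $0<z<\frac12$ consider the state $\phi(x)=\Tr(z^Nx)/\Tr(z^N)$ on the operators on $\bigoplus_jF_j$. It satisfies $\phi(x\ell_\mu^*)=z\phi(\ell_\mu^*x)$. Define $\omega_a(z)$ on $F_a$ by
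$$\langle\omega_a(z)\xi,\eta\rangle=\phi\big(\ell(\eta)^*\ell(\xi)\big).$$
By (\ref{eq:normal}) these operators satisfy (\ref{eq:omega}) with $z^cq^{c^2}$ in place of $q^{c^2}$. So $\omega_a(z)$ is a rational function of $z$, with the value $\omega_a$ at $z=1$.

Next, $\ell_\mu^*\ell(\xi)=\ell(\ell_\mu^*\xi)+q^a\ell(\xi)\ell_\mu^*$ for $\xi\in F_a$. For $\eta\in F_{a-1}$ this gives
$$\langle\omega_a(z)\xi,e_\mu\eta\rangle=\langle\omega_{a-1}(z)\ell_\mu^*\xi,\eta\rangle+zq^a\langle\omega_a(z)\xi,\eta e_\mu\rangle .$$
Let $\kappa_a:e_\mu\eta\mapsto\eta e_\mu$ be the cyclic shift on $F_a$. At $z=1$ the last identity says that
$$(1-q^a\kappa_a^*)\,\omega_a=\Delta_{1,a-1}^{-1}(1\otimes\omega_{a-1})\Delta_{1,a-1}.$$
Therefore
$$\det\omega_a=\frac{(\det\omega_{a-1})^2}{\det(1-q^a\kappa_a)}.$$
An orbit of $\kappa_a$ which consists of $l$ words contributes $1-q^{al}\geq\lambda$ to the denominator. By Burnside's lemma there are at most $2^{a+1}/a$ orbits. Hence, for $a\leq k$,
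\begin{equation}\label{eq:det}
\tr\log\omega_a\leq2(1+\log k)\log(1/\lambda)\leq Ck^{1/4}\log k .
\end{equation}

\emph{Step 3: adding a cut.} We claim that for $0<a<j$
\begin{equation}\label{eq:cut}
R_{a,j-a}\geq\big(\lambda/(4j)\big)^j .
\end{equation}
Let $A_a$ be the linear reversal of words of length $a$, multiplied by $(-1)^aq^{a(a-1)/2}$. Then $\sum_{a=0}^jm_{a,j-a}(A_a\otimes1)\Delta_{a,j-a}=0$, because two colourings which differ only at the first letter cancel. Since $\Delta_{a,j-a}=(\Pi_a\otimes\Pi_{j-a})^{-1}\Pi_j$, we get
$$(1+A_j)\Pi_j^{-1}=-\sum_{0<a<j}(A_a\otimes1)(\Pi_a^{-1}\otimes\Pi_{j-a}^{-1}).$$
In the undeformed norm $\|A_a\|\leq1$, and $\|(1+A_j)^{-1}\|\leq1/\lambda$ for $j\geq2$. The recursion for the Catalan numbers gives $\|\Pi_j^{-1}\|\leq(4/\lambda)^{j-1}$. Now $R_{1,\dots,1}$ is the matrix $\Pi_j$, so its eigenvalues lie between $(\lambda/4)^{j-1}$ and $j!$. Moreover
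$$R_{1,\dots,1}=m_{a,j-a}(\Pi_a\otimes\Pi_{j-a})\Delta_{a,j-a}\leq j!\,R_{a,j-a},$$
and (\ref{eq:cut}) follows.

\emph{Step 4: reduction to a grid.} For $a+b=k$ let
$$\Theta_a=m_{a,b}(\omega_a\otimes J\omega_bJ)\Delta_{a,b}.$$
The estimate (\ref{eq:det}) is too weak for a union bound over all $a$. Let the \emph{grid} consist of $k$ and of the multiples of $l=\lceil\sqrt k\rceil$ in $[0,k]$. We shall show that, uniformly in $a$,
\begin{equation}\label{eq:grid}
\Theta_a\leq e^{o(k)}\sum_{a'\in{\rm grid}}\Theta_{a'}.
\end{equation}

For a set $S\subset\{0,\dots,k\}$ which contains $0$ and $k$ we put $R_S=R_\ba$, where $\ba$ lists the lengths of the gaps of $S$. We iterate (\ref{eq:omega}). Each cut at distance $c$ from $a$ gets the weight $q^{c^2}/(1-q^{c^2})$ or $1/(1-q^{c^2})$. Both are equal to $1/(\lambda c^2)$ up to a factor between $q^{k^2}$ and $q^{-k^2}$. Since $\lambda k^3\to0$, the operator $\Theta_a$ lies between one half of and twice the operator
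\begin{equation}\label{eq:theta}
\sum_{S\supset\{0,a,k\}}\lambda^{1-|S|}e^{-2u_S(a)}R_S,\qquad u_S(x)=\sum_{y\in S}\log\max(1,|x-y|).
\end{equation}

Fix $S\supset\{0,a,k\}$. Call a gap of $S$ \emph{long} if its length exceeds $k^{2/3}$. Call a grid point \emph{admissible} if it is not in the interior of a long gap. Let $S'$ be the set of those $y\in S$ for which the largest grid point not exceeding $y$ is admissible; in particular $0,k\in S'$. Every point of $S\setminus S'$ lies within $l$ to the right of a long gap. Thus $|S\setminus S'|\leq k^{1/3}l$, and $0\leq u_S-u_{S'}\leq o(k)$ on $[0,k]$.

If $y<y'$ are consecutive points of $S'$, then $u_{S'}$ is concave on $[y+1,y'-1]$. So there is an integer $x$ within distance $1$ of $S'$ with $u_{S'}(x)\leq u_{S'}(a)$. There is an admissible $a'$ with $|a'-x|\leq l+1$. By a telescoping sum, $u_{S'}$ changes by at most $2\log k$ between neighbouring integers. Therefore
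$$u_{S\cup\{a'\}}(a')=u_S(a')\leq u_S(a)+o(k).$$

Either $a'\in S$, or $a'$ lies in a gap of length at most $k^{2/3}$. Since $k^{2/3}\log(4k/\lambda)=o(k)$, inequality (\ref{eq:cut}) gives $R_S\leq e^{o(k)}R_{S\cup\{a'\}}$. So the summand of (\ref{eq:theta}) for $(a,S)$ is at most $e^{o(k)}$ times the summand for $(a',S\cup\{a'\})$. The latter arises from at most two sets $S$. This proves (\ref{eq:grid}).

\emph{Step 5: conclusion.} Let $a'$ be a grid point and $b'=k-a'$. By (\ref{eq:det}) and Markov's inequality, $\omega_{a'}\otimes J\omega_{b'}J\leq e^{k/10}$ on a subspace of relative codimension at most $Ck^{-3/4}\log k$. We intersect $E_k$ with the preimages of these $O(\sqrt k)$ subspaces under the maps $\Delta_{a',b'}$. (The proof of Lemma \ref{lem:mom} does not use the present lemma.) Let $V_1$ be the intersection of the result with its image under $J$. It has the required codimension, and by (\ref{eq:grid})
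\begin{equation}\label{eq:thetabound}
\langle\Theta_a\xi,\xi\rangle\leq e^{k/10+o(k)}\|\xi\|^2\qquad\text{for }\xi\in V_1,\ 0\leq a\leq k.
\end{equation}

We identify $x\otimes y$ with the operator $\langle\,\cdot\,,Jy\rangle x$. Then (\ref{eq:wick}) reads
$$W(\xi)=\sum_{a+b=k}K_a\big(B_a(\xi)\otimes1\big)K_b^*,\qquad B_a(\xi)=(\omega_a^{1/2}\otimes J\omega_b^{1/2}J)\Delta_{a,b}\xi .$$
Here $K_a$ is a row contraction with entries in $C^*(\ell_1,\ell_2)$, and $\|B_a(\xi)\|_{HS}^2=\langle\Theta_a\xi,\xi\rangle$. The products of the entries of two row contractions form again a row contraction. Since $\pi$ and $\pi'$ commute, the norm in the lemma is at most
$$\sum_{a,a'}\Big\|\sum_iB_a(\xi_i)\otimes\overline{B_{a'}(\xi_i)}\Big\|_{HS}.$$
The square of each summand is the trace of a product of two $D\times D$ Gram matrices, whose norms are bounded by (\ref{eq:thetabound}). So the sum is at most $(k+1)^2e^{k/10+o(k)}\sqrt D$.
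\end{proof}

\subsection{Traces of shuffle operators}
We recall what happens at $q=1$, see \cite{GR,Re}. The tensor algebra over $\C^2$ is the enveloping algebra of the free Lie algebra on $e_1,e_2$. The dimensions $L_d$ of the homogeneous components of this Lie algebra satisfy
$$\prod_{d\geq1}(1-z^d)^{-L_d}=\frac1{1-2z},\qquad L_d\leq\frac{2^d}d .$$
By the Poincar\'e--Birkhoff--Witt theorem, the ordered products of the elements of a homogeneous Lie basis form a basis of the tensor algebra. We call them \emph{monomials}.

At $q=1$ the map $\Delta_\ba$ distributes the factors of a monomial among the parts of $\ba$, and $m_\ba$ multiplies them in a new order. Reordering changes a monomial only by monomials with fewer factors. So all the operators $R_\ba$ are triangular in this basis. The diagonal entry of $R_\ba$ is the number of ways to distribute the (labelled) factors among the parts so that they get the prescribed degrees.

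\begin{proof}[Proof of Lemma \ref{lem:mom}]
On $F_j$ put $\Delta=\bigoplus_a\Delta_{a,j-a}$, $m=\Delta^*$ and $\theta=\Delta-\flip\Delta$. Let $t_j$ be the trace of $m\Delta$ at $q=1$. Its diagonal entry on a monomial with $f$ factors is $2^f$, so
$$\sum_jt_jz^j=\prod_d(1-2z^d)^{-L_d}.$$
At $z=e^{-1/k}/2$ the factor with $d=1$ is at most $Ck^2$. The product of the others is at most $\exp(4\sum_de^{-d/k}/d)\leq Ck^4$. Thus $t_j\leq Ck^62^j$ for $j\leq2k$.

The traces of $m\Delta$ and $m\flip\Delta$ are polynomials in $q$ of degree at most $j^2$ with nonnegative coefficients. Both are equal to $t_j$ at $q=1$. Since $\theta^*\theta=2(m\Delta-m\flip\Delta)$, we obtain
$$\tr\Delta^*\Delta\leq Ck^6,\qquad\tr\theta^*\theta\leq C\lambda k^8.$$

Put $\nu=\lfloor(\log k)^{1/3}\rfloor$ and $B=k^{2\nu}$. Then $\|\Delta\xi\|\leq B\|\xi\|$ and $\|\theta\xi\|\leq B\sqrt\lambda\|\xi\|$ on a subspace of relative codimension at most $Ck^8B^{-2}$. If $\ba$ has at most $\nu$ parts, then $\Delta_\ba$ is a composition of fewer than $\nu$ maps $1\otimes\Delta_{a,b}$ between spaces of dimension $2^j$. Taking a preimage does not increase the codimension.

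We can therefore intersect $O(\nu^2(2k+1)^\nu)$ subspaces and their images under $J$, and get a $J$--invariant subspace $E_j$ of relative codimension at most $k^{-10}$ on which
\begin{itemize}
\item all $\Delta_\ba$ with at most $\nu$ parts are bounded by $B^\nu$, which is moderate;
\item all $(\theta\otimes1)\Delta_{a,b}$ and $(1\otimes\theta)\Delta_{a,b}$ are bounded by $B^2\sqrt\lambda$, which is negligible.
\end{itemize}
By the second property, any permutation of the three legs of $\bigoplus_{a,b,c}\Delta_{a,b,c}\xi$ changes it by a negligible amount if $\xi\in E_j$ is a unit vector.

Now let $\eta_1,\dots,\eta_p$ be homogeneous vectors. By (\ref{eq:wick}), the moment $\tau(W(\eta_1)\cdots W(\eta_p))$ is a sum over the pair partitions with no line inside a single $\eta_x$, with the weight $q$ for each crossing. We fix the numbers $n_{xy}$ of lines between $\eta_x$ and $\eta_y$. The corresponding part of the sum is
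\begin{equation}\label{eq:network}
q^{\sum_{x<x'<y<y'}n_{xy}n_{x'y'}}\ {\rm Contr}\big(\Delta_{\ba_1}\eta_1\otimes\cdots\otimes\Delta_{\ba_p}\eta_p\big).
\end{equation}
Here $\ba_x$ lists the $n_{xy}$ in the order $y=x-1,\dots,1,p,\dots,x+1$. The two legs which belong to $\{x,y\}$ are contracted by the symmetric form $(\zeta,\zeta')\mapsto\langle\zeta,J\zeta'\rangle$. Indeed, this form counts the crossings between lines joining the same two vectors, and $\Delta_{\ba_x}$ counts the crossings between lines which have only $\eta_x$ in common.

By the Cauchy--Schwarz inequality the contraction is bounded by $\prod_x\|\Delta_{\ba_x}\eta_x\|$. For fixed $p$ there are polynomially many arrays $(n_{xy})$. So $\|W(\xi)\|_p$ is moderate for even $p$.

For $p=4$, a change of the order of the four factors affects (\ref{eq:network}) in two ways only. It changes the power of $q$, which is $1-O(\lambda k^2)$, and it permutes the three legs at each vertex. So the fourth moments of unit vectors from the spaces $E_j$ do not depend on the order, up to a negligible error. Hence $\|[W(\xi),W(\eta)]\|_2$ is negligible, and so are the $L^p$ norms.
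\end{proof}

The next proof is a sieve. It selects the monomials which have no factor of small degree.

\begin{proof}[Proof of Lemma \ref{lem:sieve}]
Consider the selfadjoint operator
$$\mathcal N=\sum_{r\geq1}\frac{(-1)^{r-1}}r\sum_{\substack{j_1,\dots,j_r\geq1\\j_1+\cdots+j_r\leq c_0}}R_{j_1,\dots,j_r,\,k-j_1-\cdots-j_r}.$$
First let $q=1$. Denote by ${\rm Surj}(f,r)$ the number of surjections from $f$ points onto $r$ points. The identity $\log e^x=x$ gives $\sum_r(-1)^{r-1}{\rm Surj}(f,r)/r=\delta_{f1}$. So the diagonal entry of $\mathcal N$ is the number $f$ of factors of degree at most $c_0$. The diagonal entry of $Z$ is at most $2c_0k^{c_0}$, and it vanishes if $f=0$.

We regard $f$ as a function of a uniformly chosen monomial of degree $k$. Then $2^k\E x^f$ is the coefficient of $z^k$ in
$$\frac{\chi_x(z)}{1-2z},\qquad\chi_x(z)=\prod_{d\leq c_0}\Big(\frac{1-z^d}{1-xz^d}\Big)^{L_d}.$$
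Thus $\E x^f$ is the $k$-th partial sum of the series $\chi_x(1/2)$. For $x=3/2$ the coefficients are nonnegative, so
$$\E(3/2)^f\leq\exp\Big(\sum_{d\leq c_0}2/d\Big)\leq(ec_0)^2 .$$
For $x=0$ we have $\chi_0(1/2)\geq(ec_0)^{-2}$. The tail of this series is at most $e^{-k/c_0}\prod_{d\leq c_0}(1+e\,2^{-d})^{L_d}\leq e^{-k/c_0}(ec_0)^3$. So the probability $p_0$ of $f=0$ is at least $(ec_0)^{-2}/2$.

Let $l=\lfloor(\log k)^{10}\rfloor$, let $T_l$ be the Chebyshev polynomial, and put
$$\psi(x)=T_l\Big(1+\frac{1-x}{50l}\Big)\Big/\,T_l\Big(1+\frac1{50l}\Big).$$
The denominator is at least $\frac12e^{\sqrt l/10}$. The modulus of the numerator is at most $1$ for $1\leq x\leq100l+1$, and at most $(x/(25l))^l\leq e^{x/25}$ for larger $x$. Thus
$$\psi(0)=1,\qquad|\psi(x)|\leq2e^{-\sqrt l/10}e^{x/25}\quad\text{for }x\geq1.$$
Let $B=\psi(\mathcal N)$. Since $e^{4/25}<3/2$, at $q=1$ we have
\begin{equation}\label{eq:sieve}
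|\tr B-p_0|+\tr(B^2-B)^2+\tr(B^2Z)=O\big(e^{-(\log k)^5/20}\big).
\end{equation}

Each of these traces is a linear combination of traces of products of at most $4l$ operators $R_\ba$. The moduli of the coefficients sum to $e^{O(c_0l)}$. Each $R_\ba$ which occurs is a sum of at most $k^{c_0}$ permutations, multiplied by powers of $q$ with exponents at most $k^2$. So passing from $1$ to $q=1-\lambda$ changes the traces by at most $\lambda\exp(O((\log k)^{14}))$. As $\lambda\leq\exp(-k^{1/4})$, the estimate (\ref{eq:sieve}) holds also for our $q$.

Let $p$ be the spectral projection of $B$ for $[\frac12,\infty)$. For real $x$ we have $x-2|x^2-x|\leq1_{[1/2,\infty)}(x)\leq4x^2$. Hence $\tr p\geq p_0/2$ and $\tr(pZ)\leq4\tr(B^2Z)$. So the quadratic form of $Z$ is at most $e^{-(\log k)^4}$ on a subspace of relative dimension at least $p_0/4\geq(\log k)^{-7}$. The min--max principle finishes the proof.
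\end{proof}

\subsection{The spectral gap of two generators}
\'Sniady \cite{Sn2} used the operators $d_\mu$ to obtain a spectral gap when $n$ is large. We need a gap for two generators, of the correct order in $\lambda$. We get it from a positive commutator estimate of Mourre's type.

\begin{lemma}\label{lem:mourre}
Let $p_\mu$ be the spectral projection of $|\ad G_\mu|$ for $(\sqrt\lambda\,k^{-3},\infty)$. For every unit vector $y\in\Fo$ orthogonal to $\Omega$ we have $\|p_1y\|+\|p_2y\|\geq1/(Ck^2)$.
\end{lemma}

\begin{proof}
All indexes $\mu,\nu$ run over $\{1,2\}$. By (\ref{eq:rel}),
\begin{equation}\label{eq:dd}
d_\mu^*d_\nu=2\delta_{\mu\nu}(1-q^N)+d_\nu d_\mu^*-\lambda(\ell_\nu\ell_\mu^*+r_\nu r_\mu^*).
\end{equation}
Consequently
$$0\leq[d_\mu^*,d_\mu]\leq2(1-q^N)\leq\sum_\nu[d_\nu^*,d_\nu].$$

Let $b_N$ be the norm of $\sum d_\mu d_\mu^*$ in degree $N$. The operator matrix $(d_\mu^*d_\nu)_{\mu\nu}$ has norm $b_{N+1}$ in degree $N$. The matrix $(d_\nu d_\mu^*)_{\mu\nu}$ is at most $b_N$, by the Cauchy--Schwarz inequality. By (\ref{eq:rel}) the matrices $(\ell_\nu\ell_\mu^*)_{\mu\nu}$ and $(r_\nu r_\mu^*)_{\mu\nu}$ are at least $-1/q\geq-2$. So (\ref{eq:dd}) gives $b_{N+1}\leq b_N+2\lambda N+4\lambda$, whence
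$$b_N\leq\lambda N(N+3).$$
We also have $\|d_\mu\|\leq2/\sqrt\lambda$.

Put $N_1=\lfloor1/(k\lambda)\rfloor-1$ and $g_N=(\min(N,N_1)+5)^{-1+1/k}$. Note that $(N_1+5)^{1/k}\leq C$. For $N\leq N_1+1$ Bernoulli's inequality gives
$$0\leq(g_{N-2}-g_N)b_N\leq2(1-1/k)\lambda Ng_N,$$
and for larger $N$ we have $g_{N-2}=g_N$. Let $Q_\mu$ act in degree $N$ as
$$Q_\mu=g_Nd_\mu^*d_\mu-g_{N-2}d_\mu d_\mu^*=g_N[d_\mu^*,d_\mu]-(g_{N-2}-g_N)d_\mu d_\mu^* .$$
Then $\|Q_\mu\|\leq Ck\lambda$. For $N\leq N_1+1$ we have $1-q^N\geq\lambda N(1-1/(2k))$, so $Q_1+Q_2\geq\lambda Ng_N/k$. For larger $N$ we have $Q_1+Q_2\geq\lambda N_1g_{N_1}$. Thus
\begin{equation}\label{eq:pos}
Q_1+Q_2\geq\frac\lambda{6k}\qquad\text{on }\Omega^\perp .
\end{equation}

Let $x=\sum x_N$ be any vector. Since $d_\mu^*$ vanishes in degrees $0$ and $1$,
$$\langle Q_\mu x,x\rangle=\sum_{N\geq0}g_N\,\Re\langle d_\mu x_N+d_\mu^*x_{N+2},\ d_\mu x_N-d_\mu^*x_{N+2}\rangle .$$
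The first entry is the component of degree $N+1$ of $(\ad G_\mu)x$. The norms of $d_\mu$ in degree $N$ and of $d_\mu^*$ in degree $N+2$ are at most $Ck\sqrt\lambda/g_N$. Hence
$$|\langle Q_\mu x,x\rangle|\leq Ck\sqrt\lambda\,\|(\ad G_\mu)x\|\,\|x\|.$$
For $x=(1-p_\mu)y$ the right hand side is at most $C\lambda k^{-2}$. By (\ref{eq:pos}) and the bound on $\|Q_\mu\|$,
$$\frac\lambda{6k}\leq C\lambda k^{-2}+Ck\lambda\big(\|p_1y\|+\|p_2y\|\big),$$
which proves the lemma.
\end{proof}

\subsection{Properties of the family}
\begin{proof}[Proof of Proposition \ref{prop:family}]
Property (\ref{p:mom}) holds because $V\subset E_k$. Property (\ref{p:min}) follows from Lemma \ref{lem:norm} and $D\geq2^k/k$.

\emph{Property (\ref{p:h}).} Consider the positive operators on $F_c$ given by
$$\rho_c=D^{-1}({\rm id}\otimes\Tr)\big(\Delta_{c,k-c}\,p_V\,\Delta_{c,k-c}^*\big),$$
where $p_V$ is the projection onto $V$. As before we regard $\rho_c$ as a vector in $F_c\otimes F_c$. By (\ref{eq:wick}) and $J\xi_i=\xi_i$, the component of degree $2c$ of $h\Omega$ is $m_{c,c}\rho_c$. Hence
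$$\|h-1\|_2^2=\sum_{c=1}^k\|m_{c,c}\rho_c\|^2 .$$
For $c\leq c_0$ we use $\|m_{c,c}\|^2=\|R_{c,c}\|\leq4^c$. Since $V\subset V_2$, we have $\|\rho_c\|_{HS}\leq\Tr\rho_c\leq e^{-(\log k)^4}$. So these terms are negligible.

For $c>c_0$ we use the following form of (\ref{eq:normal}):
$$\Delta_{c,c}m_{c,c}=\sum_xq^{x^2}(m_{c-x,x}\otimes m_{x,c-x})(1\otimes\flip\otimes1)(\Delta_{c-x,x}\otimes\Delta_{x,c-x}).$$
It gives
$$\|m_{c,c}\rho_c\|^2\leq\sum_x\|\Delta_{c-x,x}\,\rho_c\,\Delta_{c-x,x}^*\|_{HS}^2 .$$
The operator on the right is $D^{-1}$ times the partial trace over $F_{k-c}$ of $\Delta_\ba p_V\Delta_\ba^*$, where $\ba=(c-x,x,k-c)$. By Lemma \ref{lem:mom} its trace is moderate, and its norm is at most a moderate multiple of $2^{k-c}/D\leq k2^{-c}$. So these terms are negligible as well.

\emph{Properties (\ref{p:gap}) and (\ref{p:smooth}).} On any bimodule put $\mathcal D=\E(\ad W_i)^2$ and $\Phi=\E\cos(s\ad W_i)$. Since $\|s\ad W_i\|\leq1$,
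\begin{equation}\label{eq:phi}
0\leq\Phi\leq1,\qquad s^2\mathcal D/3\leq1-\Phi\leq s^2\mathcal D/2 .
\end{equation}
With ${\rm sinc}(x)=\sin x/x$ we have
$${\mathcal R}=\Phi^L\circ\tfrac12\sum_{\mu=1,2}{\rm sinc}\big(\eps\lambda^{-1/2}\ad G_\mu\big).$$
Property (\ref{p:smooth}) follows from (\ref{eq:phi}), because $(1-x)x^{2L}\leq1/(2L)$ on $[0,1]$. For $|x|\geq\eps k^{-3}$ we have ${\rm sinc}^2(x)\leq1-\eps^2/(Ck^6)$. So Lemma \ref{lem:mourre} gives property (\ref{p:gap}), even with $\eps^2/(Ck^{10})$ in place of $\eps^3$.

\emph{Property (\ref{p:comm}).} Write $U_1=Y_1X_1$ and $U_2=Y_2X_2$, and put
$$Z_i=W_i-X_1^*X_2W_iX_2^*X_1=(1-e^{A_1}e^{A_2})W_i .$$
Here $A_1$ and $A_2$ have the form $\ii\sigma(d_\mu+d_\mu^*)$ with $|\sigma|\leq\eps/\sqrt\lambda$. They generate groups of isometries of every $L^p(M)$. By Taylor's formula,
$$\Big\|Z_i+\sum_{0<r+r'<r_0}\frac{W(A_1^rA_2^{r'}\xi_i)}{r!\,r'!}\Big\|_p\leq\sum_{r+r'=r_0}\|W(A_1^rA_2^{r'}\xi_i)\|_p .$$
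By the bound on $b_N$ in the proof of Lemma \ref{lem:mourre}, the operators $\sigma d_\mu$ and $\sigma d_\mu^*$ have norm at most $C\eps k$ in degrees up to $2k$. Since $\xi_i\in V_3$, the vector $A_1^rA_2^{r'}\xi_i$ is a sum of vectors from the spaces $E_j$ whose norms add up to at most $(C\eps k)^{r+r'}$. As $r_0\to\infty$, the remainder is negligible.

Lemma \ref{lem:mom} now shows that for each fixed $p$, uniformly in $i,j,X_1,X_2$,
\begin{equation}\label{eq:Z}
\|Z_i\|_p\leq\eps^{1-o(1)},\qquad\|[W_j,Z_i]\|_p\text{ is negligible}.
\end{equation}
The same argument with $A_1=0$ shows that $b=X_2W_iX_2^*$ has negligible commutators with all $W_j$.

The unitary $Y'=Y_1^*Y_2$ is a product of $2L$ independent factors $e^{\pm\ii sW_j}$, and it is independent of $b$. By (\ref{eq:phi}), for fixed $b$,
$$\E\|Y'bY'^*-b\|_2^2=2\langle(1-\Phi^{2L})b,b\rangle\leq2Ls^2\langle\mathcal Db,b\rangle .$$
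This is negligible, because $Ls^2\leq2\eps^{-50}$. For $y=U_1^*U_2=X_1^*Y'X_2$ we have
$$[W_i,y]-Z_iy=X_1^*(b-Y'bY'^*)X_1y,$$
so this difference is negligible in every norm $\nm{\cdot}_p$. By the Leibniz rule, H\"older's inequality and (\ref{eq:Z}), it follows inductively that
$$\nabla^ry-Z_{i_1}\cdots Z_{i_r}y$$
is negligible in every $\nm{\cdot}_p$, for each fixed $r$. We take $r=10$ and use (\ref{eq:Z}) once more.
\end{proof}

\subsection{The bimodules of the deformation}
The weak containments in the next proof are essentially those of \cite{Av}. We include the short argument.

\begin{proof}[Proof of Lemma \ref{lem:bimod}]
We first show that $\Ka'$ is weakly coarse, and that so is the relative tensor power $\Ka^{\otimes r}$ for some $r=2^j$ which depends only on $q'$ and $n'$. Amplification preserves relative tensor products and weak coarseness, so we may assume that $P^e=P$. If $q'=0$, then $\tilde P=P*P$, and $\Ka,\Ka'$ are multiples of $L^2(P)\otimes L^2(P)$. So let $q'\neq0$ and $n'<\infty$.

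Suppose that $\langle x\zeta y,\zeta\rangle=\tau(\varphi_\zeta(x)y)$, where $\varphi_\zeta$ is a Hilbert--Schmidt operator on $L^2(P)$. Then this positive functional on $P\otimes P^{\rm op}$ is continuous for the minimal norm. If this holds for a dense set of vectors $\zeta$, the bimodule is weakly coarse.

For a Wick polynomial $\zeta\in\Ka'$, the map $\varphi_\zeta(x)=E_P\alpha_{-\pi/2}(\zeta^*x\zeta)$ vanishes in high degrees. It has finite rank, so $\Ka'$ is weakly coarse.

Next consider the $q'$--Gaussian algebra of $H\oplus H^{\oplus r}$, and call the letters from $H^{\oplus r}$ marked. This algebra contains $r$ copies of $\tilde P$. Multiplying elements of these copies embeds $\Ka^{\otimes r}$ isometrically into the bimodule spanned by the words with at least $r$ marked letters. Let $\zeta$ be a Wick polynomial in this bimodule, and let $x\in P$ have degree $N$. By (\ref{eq:wick}), $\varphi_\zeta(x)=E_P(\zeta^*x\zeta)$ is a fixed finite linear combination of terms
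$$E_P\big(\ell\cdots\ell\ \ell^*\cdots\ell^*\ r\cdots r\ r^*\cdots r^*\,x\big).$$
In a nonzero term no marked letter occurs among the right annihilation operators. We move the left annihilation operators to the right by (\ref{eq:rel}). Every marked right creation operator must be contracted, since otherwise $E_P$ kills the term. Each contraction gives a factor $q'^{\,N-O(1)}$. So $\varphi_\zeta$ has norm $O(|q'|^{rN})$ in degree $N$. It is a Hilbert--Schmidt operator as soon as $n'|q'|^{2r}<1$.

For $z\in\Ka'$ we can now take $\zeta=z$. For $z\in\Ka$, let $\mathcal B$ be the commutant of the right action of $P^e$ on $\Ka\oplus L^2(P^e)$, with its canonical semifinite trace. The space $L^2(\mathcal B)$ consists of $2\times2$ matrices. Its upper right corner is $\Ka$, and its upper left corner is $\Ka\otimes_{P^e}\overline\Ka\cong\Ka^{\otimes2}$.

The vector $z_1=|z^*|\in\Ka^{\otimes2}$ satisfies $\langle xz_1,z_1\rangle=\langle xz,z\rangle$. We apply (\ref{eq:lip}) to $z+z^*$ and to the absolute value. This gives $\|[x,z_1]\|\leq\sqrt2\,\|[x,z]\|_2$ for selfadjoint $x$. Repeating the construction $j$ times, we obtain the required $\zeta\in\Ka^{\otimes r}$ with $K=2^{j/2}$.
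\end{proof}

\begin{thebibliography}{BCKW}
\bibitem[AJW]{AJW} Amrutam, T., Jekel, D.\ and Wasilewski, M.: Simplicity of $q$-Gaussian $C^*$-algebras. arXiv:2606.10723 (2026)
\bibitem[Av]{Av} Avsec, S.: Strong solidity of the $q$-Gaussian algebras for all $-1<q<1$. arXiv:1110.4918 (2011)
\bibitem[BCKW]{BCKW} Borst, M., Caspers, M., Klisse, M.\ and Wasilewski, M.: On the isomorphism class of $q$-Gaussian $C^*$-algebras for infinite variables. Proc.\ Amer.\ Math.\ Soc.\ \textbf{151}, 737--744 (2023)
\bibitem[BKS]{BKS} Bo\.zejko, M., K\"ummerer, B.\ and Speicher, R.: $q$-Gaussian processes: non-commutative and classical aspects. Commun.\ Math.\ Phys.\ \textbf{185}, 129--154 (1997)
\bibitem[BS]{BS} Bo\.zejko, M.\ and Speicher, R.: An example of a generalized Brownian motion. Commun.\ Math.\ Phys.\ \textbf{137}, 519--531 (1991)
\bibitem[Ca]{Ca} Caspers, M.: On the isomorphism class of $q$-Gaussian $W^*$-algebras for infinite variables. C.\ R.\ Math.\ \textbf{361}, 1711--1716 (2023)
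\bibitem[DY]{DY} Ding, C.\ and Yang, Z.: Non-isomorphism of $q$-Gaussian von Neumann algebras in infinite variables. arXiv:2609.07052 (2026)
\bibitem[Dyk]{Dy} Dykema, K.: Interpolated free group factors. Pacific J.\ Math.\ \textbf{163}, 123--135 (1994)
\bibitem[GR]{GR} Garsia, A.M.\ and Reutenauer, C.: A decomposition of Solomon's descent algebra. Adv.\ Math.\ \textbf{77}, 189--262 (1989)
\bibitem[GS]{GS} Guionnet, A.\ and Shlyakhtenko, D.: Free monotone transport. Invent.\ Math.\ \textbf{197}, 613--661 (2014)
\bibitem[MS]{MS} Miyagawa, A.\ and Speicher, R.: A dual and conjugate system for $q$-Gaussians for all $q$. Adv.\ Math.\ \textbf{413}, 108834 (2023)
\bibitem[No]{No} Nou, A.: Non injectivity of the $q$-deformed von Neumann algebra. Math.\ Ann.\ \textbf{330}, 17--38 (2004)
\bibitem[OAI]{OAI} OpenAI: An isomorphism of the free group factors. Preprint, github.com/openai/math (2026)
\bibitem[Pe]{Pe} Peterson, J.: On ultraproduct approximations and property (T) factors. arXiv:2605.16669 (2026)
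\bibitem[Po1]{Po1} Popa, S.: Free-independent sequences in type $II_1$ factors and related problems. Ast\'erisque \textbf{232}, 187--202 (1995)
\bibitem[Po2]{Po2} Popa, S.: On Ozawa's property for free group factors. Int.\ Math.\ Res.\ Not.\ 2007, Art.\ ID rnm036 (2007)
\bibitem[Ra]{Ra} R\u adulescu, F.: Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index. Invent.\ Math.\ \textbf{115}, 347--389 (1994)
\bibitem[Re]{Re} Reutenauer, C.: Free Lie algebras. Oxford: Oxford University Press, 1993
\bibitem[Ri]{Ri} Ricard, \'E.: Factoriality of $q$-Gaussian von Neumann algebras. Commun.\ Math.\ Phys.\ \textbf{257}, 659--665 (2005)
\bibitem[Sn1]{Sn1} \'Sniady, P.: Gaussian random matrix models for $q$-deformed Gaussian variables. Commun.\ Math.\ Phys.\ \textbf{216}, 515--537 (2001)
\bibitem[Sn2]{Sn2} \'Sniady, P.: Factoriality of Bo\.zejko--Speicher von Neumann algebras. Commun.\ Math.\ Phys.\ \textbf{246}, 561--567 (2004)
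\bibitem[Za]{Za} Zagier, D.: Realizability of a model in infinite statistics. Commun.\ Math.\ Phys.\ \textbf{147}, 199--210 (1992)
\end{thebibliography}
\end{document}
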